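\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\ee}{\mathsf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\lsz}{\lesssim_{C_0}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
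\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\title{The stability threshold for 3D monotone shear flows\\ in Sobolev regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the 3D incompressible Navier--Stokes equations on $\T\times\R\times\T$ near a strictly monotone shear flow whose Rayleigh operator has no eigenvalues. The profile need not be close to linear, and it may either diffuse or be held fixed by a force. We prove that perturbations of size $\delta\,\mathbf{Re}^{-1}$ in a Sobolev space of fixed order give global solutions that stay $O(\delta)$ close to the shear flow, undergo inviscid damping, and lose their streamwise dependence on the time scale $\mathbf{Re}^{1/3}$. The exponent $1$ is optimal. To our knowledge it had been established only in the setting of the Couette flow. The proof uses Fourier multipliers that demand more regularity of a wave before its critical time than after it.
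\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

\subsection{Presentation of the problem}

Let $\nu=\mathbf{Re}^{-1}$, $\T=\R/2\pi\mathbb Z$ and $(x,y,z)\in\T\times\R\times\T$. Given a profile $U_{in}(y)$ and $\iota\in\{0,1\}$, put $U(s,y)=e^{\iota s\partial_y^2}U_{in}$. Primes on $U$ denote $y$ derivatives. The shear flow $U(\nu t,y)e_1$ solves
\[
\partial_tv+v\cdot\nabla v+\nabla p=\nu\Delta v-(1-\iota)\nu U''e_1,\qquad \dv v=0 .
\]
For $\iota=1$ there is no force and the profile diffuses. For $\iota=0$ a force keeps it stationary. In both cases $u=v-Ue_1$ satisfies
\begin{equation}\label{NS}
\partial_tu+U\partial_xu+U'u^2e_1+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \dv u=0,\qquad u(0)=u_{in}.
\end{equation}
We make two assumptions.
\begin{itemize}
\item[(M)] $c_0\le U_{in}'\le c_0^{-1}$ for some $c_0>0$, and $U_{in}''\in H^j(\R)$ for every $j$.
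\item[(S)] For all $s\ge0$ and all $\alpha=\sqrt{k^2+l^2}$ with $(k,l)\in\mathbb Z^2$, $k\ne0$, the Rayleigh operator $U-U''(\partial_y^2-\alpha^2)^{-1}$ has no eigenvalue, real or not, on $L^2(\R)$.
\end{itemize}
Our question is the following. \emph{For which $\gamma$ do Sobolev perturbations of size $\nu^\gamma$ remain close to such a flow as $\nu\to0$, and is the answer the same as for the Couette flow $U=y$?} The infimum of these $\gamma$ is called the stability threshold.

\subsection{Background and previous work}

For the 3D Couette flow, Bedrossian, Germain and Masmoudi proved stability for $\gamma=1$ in Gevrey classes \cite{BGMI} and for $\gamma=3/2$ in Sobolev spaces \cite{BGM}. Wei and Zhang \cite{WZ} reached $\gamma=1$ in $H^2$, and Chen, Wei and Zhang \cite{CWZ3} did so in a channel with no-slip walls. The same exponent was recently obtained on $\T\times\R^2$ under a low frequency condition \cite{CYY}. All of these works concern the linear profile. For the non-monotone Kolmogorov and Poiseuille flows, see \cite{LWZ,CDLZ}, where the exponents are near $7/4$.

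General monotone profiles have been studied extensively in two dimensions. Linear inviscid damping was proved in \cite{WZZ}. Estimates uniform in the viscosity are in \cite{GNRS,Jia,CWZ2}, and nonlinear thresholds are in \cite{LZ,BH,LSZ}. The heat flow can turn a stable profile into an unstable one \cite{LZ2}, which is why (S) is imposed for all $s$.

We know of no result that identifies the threshold for a 3D monotone profile that is not close to Couette. Two difficulties meet there. At $\gamma=1$ the flow drifts by an amount independent of $\nu$ to a shear $V(y,z)e_1$, so the spanwise frequencies no longer decouple. In addition, the nonlocal term containing $U''$ is not small, and only the qualitative hypothesis (S) is available to control it.

\subsection{Streak solutions}

Write $f_0=P_0f$ for the average of $f$ in $x$, and $f_{\neq}=f-f_0$. The solution of \eqref{NS} with data $P_0u_{in}$ is independent of $x$ and is called a \emph{streak}. It has the form $(b,\nu w^2,\nu w^3)(\nu t,y,z)$, where
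\begin{equation}\label{streak}
\partial_sw+w\cdot\nabla w+\nabla\pi=\Delta w,\qquad \dv w=0,\qquad \partial_sb+w\cdot\nabla b+U'w^2=\Delta b .
\end{equation}

\begin{proposition}[Streaks]\label{prop:streak}
Assume (M), and let $\sigma\ge6$ be an integer and $\nu\le1$.
\begin{itemize}
\item[(i)] If $\norm{u_{in}}_{H^\sigma}\le\delta\nu$ with $\delta$ small, then $(b,w)$ is global and, with time norms taken in $s$,
\[
\norm{(b,w)}_{L^\infty H^\sigma}+\norm{\nabla(b,w)}_{L^2H^\sigma}+\norm{\partial_sb}_{(L^2\cap L^\infty)H^{\sigma-2}}\lesssim\delta,\qquad \norm{b(s)}_{H^{\sigma-2}}\lesssim\delta(\nu+s).
\]
\item[(ii)] Let $w_*(y,z)\in C_c^\infty$ be divergence free with $w_*^2\not\equiv0$. There is $c_*>0$ such that, whenever $\nu\le\epsilon\le1$, the solution of \eqref{NS} with data $\epsilon(0,w_*^2,w_*^3)$ satisfies $\sup_t\norm{u^1(t)}_{L^2}\ge c_*$.
\end{itemize}
\end{proposition}

The proof is in \S\ref{sec:streak}.

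\subsection{Linear effects}

At zero frequency in $x$, the term $U'u^2$ in \eqref{NS} makes $u^1_0$ grow linearly until $t\sim\nu^{-1}$. This is the \emph{lift-up effect} \cite{EP}, and it is responsible for Proposition \ref{prop:streak}(ii).

For the other frequencies, the linearization of \eqref{NS} gives the Orr--Sommerfeld equation
\[
(\partial_t+U\partial_x-\nu\Delta)\Delta u^2=U''\partial_xu^2 .
\]
Consider a wave with frequency $k>0$ in $x$ and $\eta$ in $y$. The shear decreases $\eta$ at a steady rate. The wave is unmixed while $\eta>0$, passes its \emph{critical time} at $\eta=0$, and is mixed afterwards. Since $\Delta u^2$ stays bounded, $u^2$ is amplified before the critical time and decays after it (\emph{inviscid damping}). The components $u^1$ and $u^3$ do not decay at this stage, so their derivatives grow (\emph{vortex stretching}). Viscosity stops this growth when $|\eta|\sim\nu^{-1/3}$ (\emph{enhanced dissipation}).

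\subsection{Statement of results}

\begin{theorem}\label{thm}
There is an absolute constant $\sigma$ with the following property. Assume (M) and (S). Then there are $\delta_0,\nu_0,c>0$, depending only on $U_{in}$, such that if $\nu\le\nu_0$ and $u_{in}$ is divergence free with
\[
\epsilon:=\norm{u_{in}}_{H^\sigma}\le\delta_0\nu,
\]
then the solution of \eqref{NS} is global and, for all $t\ge0$,
\begin{subequations}\label{main}
\begin{align}
\norm{u_0^1(t)}_{H^2}\lesssim\epsilon\nu^{-1},\qquad \norm{u_0^{2,3}(t)}_{H^1}&\lesssim\epsilon,\\
\norm{u_{\neq}(t)}_{L^2}+\nu^{1/3}\norm{\nabla u_{\neq}(t)}_{L^2}&\lesssim\epsilon\, e^{-c\nu^{1/3}t},\label{mainED}\\
\norm{\nabla u^2_{\neq}}_{L^2(0,\infty;L^2)}&\lesssim\epsilon,\label{mainID}\\
\nu\norm{u^1_0(t)-b(\nu t)}_{H^2}+\norm{u_0^{2,3}(t)-\nu w(\nu t)}_{L^2}&\lesssim\epsilon^2\nu^{-1/2}.\label{mainstreak}
\end{align}
\end{subequations}
Moreover, $\norm{\nabla u(t)}_{L^2}\to0$ as $t\to\infty$.
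\end{theorem}

Estimate \eqref{mainED} is enhanced dissipation and \eqref{mainID} is inviscid damping. By \eqref{mainstreak}, the solution is attracted to the streak determined by the average of its data, up to a quadratic error.

\begin{remark}[Optimality]
Data of size $\nu^\gamma$ with $\gamma>1$ stay $o(1)$ close to the shear flow by the theorem. For $\gamma\le1$ this fails by Proposition \ref{prop:streak}(ii). In this sense the threshold is exactly $1$. We make no claim about turbulence above it. We also do not optimize $\sigma$, so for the Couette flow itself \cite{WZ} remains stronger.
\end{remark}

\begin{remark}[Examples]
Assumption (S) holds if $U_{in}''$ never vanishes, for instance if $U_{in}'=A+\tanh(y/\ell)$ with $A>1$ and $\ell>0$. The sign of $U''$ is preserved by the heat flow, and Rayleigh's criterion excludes non-real eigenvalues. A real eigenvalue $U(y_*)$ would force the stream function $\psi$ to vanish at $y_*$. Then $F=\psi/(U-U(y_*))$ would satisfy $\int(U-U(y_*))^2(|F'|^2+\alpha^2|F|^2)=0$. Profiles with inflection points are allowed whenever (S) holds.
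\end{remark}

\subsection{Brief discussion of the results and new ideas}

The key idea comes from \cite{BGM}. One measures each unknown with a Fourier multiplier that decreases after the critical time, so as to compensate for stretching, and adds bounded multipliers that produce inviscid damping and enhanced dissipation. From \cite{WZ} we take the unknown $W=u^2+(V_z/V_y)u^3$, which obeys a closed equation near a streak when $\nu=0$.

Viscosity couples $W$ to $u^3$ through a term that is too large for an $H^2$ estimate on $W$. In \cite{WZ} this is handled by a further decomposition of $W$. We instead place $(W,u^3)$ in $H^2\times H^1$ before the critical time and in $H^1\times L^2$ after it, counting derivatives in $y$. This choice has three consequences.

First, $W$ always has exactly one more derivative than $u^3$, so the dissipation absorbs the viscous coupling. Second, the weaker pair of norms controls the nonlinearity well enough to recover the stronger pair when $\epsilon\ll\nu$.

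Third, errors at post-critical frequencies are cheap. We can therefore describe the low frequencies by an \emph{inviscid} equation with a small fixed damping, and treat both viscosity and that damping as errors (\S\ref{sec:low}). Assumption (S) enters only through an inviscid limiting absorption principle, whose proof follows the compactness method of \cite{WZZ2}. No spectral analysis near the streak is needed.

Spaces whose order differs between incoming and outgoing directions, and absorbing operators such as the one in \S\ref{sec:low}, are familiar in microlocal analysis; see \cite{FS,DZ}.

\section{Preliminaries and outline of the proof}

\subsection{Notations}

We set $\delta=\epsilon/\nu$, and $\norm{\cdot}$ is the $L^2$ norm in space. Time norms are taken on an interval $[0,T]$. Constants in $\lesssim$ depend only on $U_{in}$. Those in $\lsz$ may also depend on the bootstrap constant $C_0$. The Leray projection is $\PP$, and $f'=(f^2,f^3)$ for a vector field $f$. We fix a large absolute integer $N$, determined in \S\ref{sec:mult}, and take $\sigma=N+10$.

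\subsection{Re-formulation of the equations}

\subsubsection{Change of dependent variables}

Let $V=(U+b)(\nu t,y,z)$ and $\kappa=V_z/V_y$, where subscripts denote derivatives. Decompose the solution by
\[
\phi=u_{\neq},\qquad r=u_0^1-b,\qquad \rho=u_0'-\nu w,\qquad \bar u=(0,u_0^2,u_0^3),
\]
so that $r$ and $\rho$ vanish at $t=0$. For any vector field put $f^W=f^2+\kappa f^3$, and set
\[
W=\phi^W,\qquad Q=\Delta W,\qquad \overline W=\rho^W,\qquad \cT=\partial_t+V\partial_x-\nu\Delta .
\]
Since $\phi\cdot\nabla V=V_yW$, the nonzero frequencies solve
\begin{equation}\label{phi}
\cT\phi+V_yWe_1+\nabla p^L=\PP\cN,\qquad \Delta p^L=-2\partial_x(V_yW),
\end{equation}
where $\cN=-\cN_{\bar u}-\cN_r-(\phi\cdot\nabla\phi)_{\neq}$ and
\[
\cN_{\bar u}=\bar u\cdot\nabla\phi+\phi\cdot\nabla\bar u,\qquad \cN_r=r\partial_x\phi+(\phi\cdot\nabla r)e_1 .
\]
It follows that
\[
\cT W+(\partial_y+\kappa\partial_z)p^L=(\PP\cN)^W+S[\phi^3],\qquad S[f]:=(\kappa_t-\nu\Delta\kappa)f-2\nu\nabla\kappa\cdot\nabla f .
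\]
Apply $\Delta$. The term $2\nabla V\cdot\nabla\partial_xW$ coming from the transport cancels against the pressure. With $q=2V_{yy}+2\kappa V_{yz}-\Delta V$ we get
\begin{equation}\label{Q0}
\cT Q=q\,\partial_xW-2\nabla\kappa\cdot\nabla\partial_zp^L-\Delta\kappa\,\partial_zp^L+\Delta\big((\PP\cN)^W+S[\phi^3]\big).
\end{equation}
The zero frequencies solve
\begin{align}
(\partial_t-\nu\Delta)\rho&=\PP\cN_0,\qquad \cN_0=-\nu(w\cdot\nabla\rho+\rho\cdot\nabla w)-\rho\cdot\nabla\rho-(\phi\cdot\nabla\phi')_0,\label{rho}\\
(\partial_t-\nu\Delta)\overline W&=(\PP\cN_0)^W+S[\rho^3],\label{Wbar}\\
(\partial_t-\nu\Delta)r&=-\bar u\cdot\nabla r-\rho\cdot\nabla V-(\phi\cdot\nabla\phi^1)_0 .\label{r}
\end{align}

\subsubsection{Change of independent variables}

As in \cite{BGMI,BGM}, we straighten the streak. Let $(X,Y,Z)=(x,V,z)$, and keep the same names for functions in the new variables. The symbols $\nabla$ and $\Delta$ still denote the physical operators. We have $\partial_y=V_y\partial_Y$, $\partial_Z=\partial_z-\kappa\partial_y$, and
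\begin{gather}
\cT=\partial_t+Y\partial_X+V_t\partial_Y-\nu\Delta,\notag\\
f\cdot\nabla=f^1\partial_X+f^W\partial_y+f^3\partial_Z,\qquad \dv f=\partial_Xf^1+\partial_yf^W+\partial_Zf^3-\kappa_yf^3 .\label{null}
\end{gather}
Define $a=U'\circ U^{-1}$ and $q_0=U''\circ U^{-1}$, which are functions of $(\nu t,Y)$, and
\[
\Delta_0=\partial_X^2+(a\partial_Y)^2+\partial_Z^2,\qquad \cK=q_0\,\partial_X\Delta_0^{-1}.
\]
The bounds in (M) hold uniformly for $U(s)$. By Proposition \ref{prop:streak}, for small $\delta$ the change of variables preserves the $H^j$ norms, $j\le N$, up to constants. The functions $q-q_0$ and the coefficients of $\Delta-\Delta_0$ are $O(\delta)$ in $C^N$, and $V_t$ is $O(\nu)$ in $C^N$. With
\[
\ee(t)=e^{c\nu^{1/3}t},\qquad \varkappa(t)=\norm{\kappa(t)}_{C^{N+2}},
\]
where $c$ is fixed in \S\ref{sec:TD}, we also have
\begin{equation}\label{kappa}
\varkappa\lesssim\delta\min(1,\nu^{2/3}\ee),\qquad \norm{\kappa_t}_{L^\infty C^N}\lesssim\delta\nu,\qquad \norm{\kappa_t}_{L^2C^N}+\nu\norm{\varkappa}_{L^2}\lesssim\delta\nu^{1/2}.
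\end{equation}

\subsection{The Fourier multipliers}\label{sec:mult}

Let $\xi=(k,\eta,l)$ be dual to $(X,Y,Z)$ and $\alpha=\sqrt{k^2+l^2}$. We identify a multiplier with its symbol. For $k\ne0$ let $\zeta=\eta\operatorname{sgn}k$. The transport $\partial_t+Y\partial_X$ decreases $\zeta$ at speed $|k|$, so any weight that increases with $\zeta$ produces damping.

\medskip\noindent\underline{The multipliers $m$ and $\mu$.} Define
\[
m=\alpha+|\xi|+\zeta,\qquad \mu=\frac\pi2+\arctan\frac\zeta\alpha .
\]
Both increase with $\zeta$. We have $m\approx|\xi|$ for $\zeta\ge0$ and $m\approx\alpha$ for $\zeta\le0$. Thus
\begin{equation}\label{m}
\alpha\le m\le3|\xi|,\qquad m\approx\mu|\xi|,\qquad \partial_\zeta m=\frac{|\xi|+\zeta}{|\xi|}\gtrsim\frac{m^2}{|\xi|^2}.
\end{equation}
The weight $\mu$ plays the role of the square root of the stretching multiplier in \cite{BGM}.

\medskip\noindent\underline{The bounded multipliers.} Let $R\ge1$ be a constant, fixed in \S\ref{sec:high}. Set
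\[
L_0=\alpha+R,\qquad L_1=\alpha+(|k|/\nu)^{1/3},\qquad M^j=\exp\big(\arctan(\zeta/L_j)\big)\approx1 .
\]
The damping they produce is recorded by
\[
\Gamma^2=\frac{|k|L_0}{L_0^2+\eta^2},\qquad \Theta^2=(\nu k^2)^{1/3}+\nu|\xi|^2,\qquad \Sigma=\Gamma+\Theta .
\]
Once $R$ is fixed, $\Gamma^2\approx|k|\alpha/|\xi|^2$.

Call a weight $\omega>0$ \emph{admissible} if $|\partial_\eta\log\omega|\le N_0/|\xi|$ and $|\partial_l\log\omega|\le N_0/\alpha$ for real $\eta,l$. Only finitely many products of powers of $|k|,\alpha,|\xi|,m,\mu,M^j,\Gamma,\Theta,\Sigma$ occur below. All of them are admissible with one absolute $N_0$, uniformly in $\nu$ and $R$. The integer $N$ depends only on $N_0$.

\medskip\noindent\underline{Norms.} For a vector field with $f_0=0$, let
\[
\norm{f}_{[\omega]}=\norm{\omega|\xi|f^W}+\norm{\omega\alpha f^3}+\norm{\omega kf^1}.
\]
For arbitrary functions and vector fields, respectively, let
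\[
\norm f_{i,j}=\norm{\jap\xi^i\jap\alpha^jf},\qquad \tn f=\norm{f^W}_{1,0}+\norm{f^3}_{0,1}+\norm{\partial_Xf^1}.
\]
If $f_0=0$, then $m/\Theta\lesssim\nu^{-1/2}$ gives
\begin{equation}\label{cheap}
\norm f\lesssim\tn f\approx\norm f_{[1]},\qquad \norm f_{[m/\Theta]}\lesssim\nu^{-1/2}\tn f .
\end{equation}
Our space-time norms are
\begin{gather*}
\norm f_{\sX_\omega}=\norm{\ee\,\omega f}_{L^\infty L^2}+\norm{\ee\,\Sigma\omega f}_{L^2L^2},\qquad \norm F_{\sY_\omega}=\norm{\ee\,\Sigma^{-1}\omega F}_{L^2L^2},\\
\norm f_{\sZ^j}=\norm f_{L^\infty H^j}+\nu^{1/2}\norm{\nabla f}_{L^2H^j}.
\end{gather*}

The next lemma is proved in the appendix and is used throughout, often without comment.

\begin{lemma}\label{lem:calc}
Let $\omega$ be admissible, $f_0=0$, and $\delta$ small.
\begin{itemize}
\item[(i)] If $g=g(Y,Z)$, then $\norm{\omega(gf)}\lesssim\norm g_{C^N}\norm{\omega f}$.
\item[(ii)] If $g=g(Y)$ is bounded, then $\norm{[\omega,g]f}\lesssim\norm{\partial_Yg}_{H^N}\norm{\omega|\xi|^{-1}f}$.
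\item[(iii)] $\norm{\omega\Delta f}\approx\norm{\omega\Delta_0f}\approx\norm{\omega|\xi|^2f}$, and $\norm{\omega(\Delta-\Delta_0)f}\lesssim\delta\norm{\omega|\xi|^2f}$.
\item[(iv)] For vector fields, $\norm{\PP f}_{[\omega]}\lesssim\norm f_{[\omega]}$.
\end{itemize}
\end{lemma}

\subsection{Bootstrap}

We take for granted the standard local theory. Equation \eqref{NS} has a unique $H^\sigma$ solution, which can be continued as long as it is bounded in $L^\infty H^1\cap L^2H^2$. Its regularity justifies the energy identities below, and the norms involved are continuous in $T$. The bootstrap hypotheses on $[0,T]$ are
\begin{subequations}\label{boot}
\begin{align}
\cA:=\big\|\ee\norm\phi_{[m]}\big\|_{L^\infty}+\big\|\ee\norm\phi_{[\Sigma m]}\big\|_{L^2}&\le2C_0\epsilon,\label{bA}\\
\nu^{1/3}\norm{\ee\nabla\phi}_{L^\infty L^2}+\nu^{5/6}\norm{\ee\nabla^2\phi}_{L^2L^2}&\le2C_0\epsilon,\label{bH1}\\
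\norm W_{L^2H^1}&\le2C_0\epsilon,\label{bID}\\
\norm\rho_{\sZ^1}+\norm{\overline W}_{L^\infty H^2}&\le2\epsilon,\label{brho}\\
\nu^{1/2}\norm r_{\sZ^2}+\nu^{1/3}\norm{\ee^{-1}r}_{L^\infty H^2}&\le2\epsilon.\label{br}
\end{align}
\end{subequations}
For large $C_0$ they hold when $T$ is small.

\begin{proposition}\label{prop:boot}
If $C_0$ is large, $\nu_0$ and $\delta_0$ are small, and \eqref{boot} holds on $[0,T]$, then \eqref{boot} holds with the factors $2$ removed. Moreover,
\begin{equation}\label{quad}
\norm\rho_{\sZ^0}+\nu\norm r_{\sZ^2}\lsz\epsilon^2\nu^{-1/2}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm}]
By continuity, the solution is global and \eqref{boot} and \eqref{quad} hold for all $T$. With Proposition \ref{prop:streak}(i) this gives \eqref{main}. For \eqref{mainID} we write $\phi^2=W-\kappa\phi^3$ and note that
\[
\norm{\kappa\phi^3}_{L^2H^1}\lesssim\delta\nu^{2/3}\norm{\ee\nabla\phi}_{L^2L^2}\lesssim\epsilon .
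\]
Finally, pair \eqref{NS} with $-\Delta u$. Since $u^2$ has zero average in $(x,z)$, we have $\norm{u^2}\lesssim\norm{\nabla u}$, and so
\[
\frac d{dt}\norm{\nabla u}^2\lesssim\norm{\nabla u}^2+\nu^{-1}\norm u_{H^1}^2\norm{\nabla u}_{H^1}^2 .
\]
The right side is integrable on $(0,\infty)$, and so is $\norm{\nabla u}^2$. Hence $\norm{\nabla u}\to0$.
\end{proof}

\subsection{Choice of constants}

Section \ref{sec:lin} fixes $c$, $R$, an absorption strength $K$ and a damping rate $\lambda$, in that order, in terms of $U_{in}$. We then take $\nu_0$ small, $C_0$ large, and finally $\delta_0$ small.

\subsection{Consequences of the bootstrap hypotheses}

Set
\[
\cE=\norm W_{1,1}+\norm{\phi^3}_{0,2}+\norm{\partial_X\phi^1}_{0,1},\qquad \cD=\norm W_{2,1}+\norm{\phi^3}_{1,2}+\norm{\partial_X\phi^1}_{1,1}.
\]
Since $m\ge\alpha$ and $\Theta\gtrsim\nu^{1/6}+\nu^{1/2}|\xi|$,
\begin{equation}\label{ED}
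\norm{\ee\cE}_{L^\infty}+\nu^{1/6}\norm{\ee\cE}_{L^2}+\nu^{1/2}\norm{\ee\cD}_{L^2}\lesssim\cA .
\end{equation}
By \eqref{null} and $\dv\rho=0$, we have $\partial_Z\rho^3=\kappa_y\rho^3-\partial_y\overline W$. Therefore \eqref{brho} and Proposition \ref{prop:streak}(i) give
\begin{equation}\label{ubar}
\norm\rho_{1,1}+\norm{\bar u}_{1,1}+\norm{\bar u^W}_{H^2}\lesssim\epsilon .
\end{equation}

\section{Linear estimates}\label{sec:lin}

All functions in this section have zero average in $X$. The bootstrap hypotheses are not used.

\subsection{Transport and dissipation}\label{sec:TD}

\begin{lemma}\label{lem:TD}
Let $\omega$ be admissible and nondecreasing in $\zeta$, and let $A=\omega M^0M^1$. There is $c_1>0$, independent of $R$, such that for small $\nu$ and $\delta$ every solution of $\cT f=F$ satisfies
\begin{equation}\label{TD}
\frac12\frac d{dt}\norm{Af}^2+\norm{\Gamma Af}^2+c_1\norm{\Theta Af}^2\le\re\jap{AF,Af}.
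\end{equation}
\end{lemma}

\begin{proof}
On the Fourier side $Y\partial_X=-k\partial_\eta$. This term contributes $\int|k|(\partial_\zeta\log A)|A\hat f|^2$ to the left side, and
\[
|k|\partial_\zeta\log A\ge\Gamma^2+\frac{|k|L_1}{L_1^2+\eta^2}.
\]
Next, $\Delta_0=\partial_X^2+\partial_Z^2+\partial_Ya^2\partial_Y-a(\partial_Ya)\partial_Y$. By Lemma \ref{lem:calc}(i) and (ii),
\[
-\re\jap{A\Delta_0f,Af}\ge c_0^2\norm{|\xi|Af}^2-C\norm{Af}\norm{|\xi|Af}.
\]
Lemma \ref{lem:calc}(iii) with the weight $A/|\xi|$ bounds the contribution of $\nu(\Delta-\Delta_0)$ by $C\delta\nu\norm{|\xi|Af}^2$. The contribution of $V_t\partial_Y$ is at most $C\nu\norm{Af}\norm{|\xi|Af}$. Together these terms give at least $\frac12c_0^2\nu\norm{|\xi|Af}^2-C\nu\norm{Af}^2$ on the left side.

Considering separately $|\xi|\ge(|k|/\nu)^{1/3}$ and its complement, we find
\[
\frac{|k|L_1}{L_1^2+\eta^2}+\nu|\xi|^2\gtrsim\Theta^2 .
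\]
Since $\Theta^2\ge\nu^{1/3}$, the term $C\nu\norm{Af}^2$ is absorbed for small $\nu$.
\end{proof}

We take $c=c_1/4$ in the definition of $\ee$. Multiplying \eqref{TD} by $\ee^2$ and integrating gives
\begin{equation}\label{TDint}
\norm f_{\sX_\omega}\lesssim\norm{\omega f(0)}+\norm F_{\sY_\omega}.
\end{equation}

\subsection{The nonlocal term at high frequencies}\label{sec:high}

Let $\Pi$ be the projection on $\{|\xi|\le R\}$.

\begin{lemma}\label{lem:high}
There are constants $R$ and $K$ such that the following holds for $\omega\in\{1,\mu\}$, and also with $\ee$ replaced by $1$ in all norms. If $(\cT-\cK)f=F$, then
\begin{equation}\label{high}
\norm f_{\sX_\omega}\lesssim\norm{\omega f(0)}+\norm F_{\sY_\omega}+\norm{\ee\,\Pi f}_{L^2L^2}.
\end{equation}
If instead $(\cT-\cK+K\Pi)f=F$, then \eqref{high} holds without its last term.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:calc}, with a constant independent of $R$,
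\[
|\jap{A\cK f,Af}|\le\norm{|k|^{-1/2}|\xi|A\cK f}\norm{|k|^{1/2}|\xi|^{-1}Af}\le C\norm{|k|^{1/2}|\xi|^{-1}Af}^2 .
\]
For $|\xi|\ge R$ we have $\Gamma^2\gtrsim R|k|/|\xi|^2$. So, for $R$ and $K$ large, the right side is at most $\frac12\norm{\Gamma Af}^2+K\norm{\Pi Af}^2$. Both statements now follow from \eqref{TD}.
\end{proof}

\subsection{The nonlocal term at low frequencies}\label{sec:low}

We begin with an inviscid estimate. Let $\mathcal L=Y\partial_X-\cK$, an operator that preserves $(k,l)$.

\begin{lemma}\label{lem:inv}
Let $\lambda\in(0,1)$ and $\nu\le\nu_0(\lambda)$. If $(\partial_t+\mathcal L+\lambda)G=g$ with $G(0)=0$ and $g=\Pi g$, then
\[
\norm{\ee\,mG}_{L^2L^2}\lesssim\lambda^{-1/2}\norm{\ee g}_{L^2L^2},
\]
with a constant independent of $\lambda$.
\end{lemma}

\begin{proof}
Only finitely many $(k,l)$ occur, so fix one. Replacing $(G,g)$ by $\ee(G,g)$ changes $\lambda$ to $\lambda-c\nu^{1/3}\ge\lambda/2$, so we may drop $\ee$. We first show that
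\begin{equation}\label{Kato}
\norm G_{L^2H^{-1}}\lesssim\norm g_{L^2H^1}.
\end{equation}

Suppose that the coefficients of $\cK$ are frozen at some time, and let $g\in L^2H^1$ be arbitrary, extended by zero after $T$. The Laplace transform of $G$ is $(\tau+\lambda+\mathcal L)^{-1}$ applied to that of $g$. By Lemma \ref{lem:LAP}, this resolvent is analytic and uniformly bounded from $H^1$ to $H^{-1}$ on $\re\tau>0$. The Paley--Wiener theorem gives \eqref{Kato}.

In general, take a partition of unity $\sum\chi_j(t)^2=1$ adapted to intervals of length $\nu^{-1/2}$. On each interval $\cK$ varies by $O(\nu^{1/2})$ as an operator from $H^{-1}$ to $H^1$. Applying the frozen estimate to $\chi_jG$ and summing gives
\[
\norm G_{L^2H^{-1}}\lesssim\norm g_{L^2H^1}+\nu^{1/2}\norm G_{L^2H^1}.
\]
The group $e^{-tY\partial_X}$ has norm $O(\jap t)$ on $H^1$. Duhamel's formula with forcing $\cK G+g$ therefore gives
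\[
\norm G_{L^2H^1}\lesssim\lambda^{-2}\big(\norm G_{L^2H^{-1}}+\norm g_{L^2H^1}\big).
\]
This proves \eqref{Kato} when $\nu^{1/2}\ll\lambda^2$.

Now use the weight $m$. By \eqref{m} and Lemma \ref{lem:calc}, for some $c_2>0$,
\[
\frac12\frac d{dt}\norm{mG}^2+\lambda\norm{mG}^2+c_2\norm{m^{3/2}|\xi|^{-1}G}^2\le C\norm{m|\xi|^{-1}G}^2+C\norm g^2 .
\]
Since $Cm^2\le c_2m^3+C'$, integration in time and \eqref{Kato} finish the proof.
\end{proof}

\begin{proposition}\label{prop:lin}
For small $\nu$ and $\delta$, every solution of $(\cT-\cK)f=F$ satisfies
\[
\norm f_{\sX_\mu}\lesssim\norm{\mu f(0)}+\norm F_{\sY_\mu}.
\]
\end{proposition}

\begin{proof}
Define $f_2$ by $(\partial_t+\mathcal L+\lambda+K\Pi)f_2=K\Pi f$ and $f_2(0)=0$, and put $f_1=f-f_2$. Then
\begin{align*}
(\cT-\cK+K\Pi)f_1&=F+\lambda f_2+\nu\Delta f_2-V_t\partial_Yf_2,\\
(\partial_t+\mathcal L+\lambda)f_2&=K\Pi f_1 .
\end{align*}
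By \eqref{m}, $\mu/\Gamma\lesssim m$ and $\nu\mu|\xi|^2/\Theta\lesssim\nu^{1/2}m$. Lemma \ref{lem:high} therefore gives
\[
\norm{f_1}_{\sX_\mu}\lesssim\norm{\mu f(0)}+\norm F_{\sY_\mu}+(\lambda+\nu^{1/2})\norm{\ee\,mf_2}_{L^2L^2}.
\]
Lemma \ref{lem:inv} gives $\norm{\ee\,mf_2}_{L^2L^2}\lesssim\lambda^{-1/2}\norm{f_1}_{\sX_\mu}$. Fix $\lambda$ small and then $\nu_0$ small, so that the last term is absorbed. This bounds $\ee\,\Pi f_1$ and $\ee f_2$, and hence $\ee\,\Pi f$, in $L^2L^2$. We conclude by \eqref{high}.
\end{proof}

\section{Energy estimates on the nonzero frequencies}

In this section we improve \eqref{bA}, \eqref{bH1} and \eqref{bID}.

\subsection{Nonlinear terms}

\begin{lemma}\label{lem:NL}
Under \eqref{boot},
\begin{subequations}
\begin{align}
\big\|\ee\tn{\phi\cdot\nabla\phi}\big\|_{L^2}+\big\|\tn{\cN}\big\|_{L^2}+\nu^{1/6}\big\|\ee\tn\cN\big\|_{L^2}&\lsz\delta\nu^{1/2}\epsilon,\label{NL1}\\
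\big\|\ee\norm\cN_{[m/\Theta]}\big\|_{L^2}&\lsz\delta\epsilon .\label{NL2}
\end{align}
\end{subequations}
\end{lemma}

\begin{proof}
We use the product laws of Lemma \ref{lem:prod}, the identities \eqref{null}, and
\[
(f\cdot\nabla g)^W=f\cdot\nabla g^W-(f\cdot\nabla\kappa)g^3 .
\]

\emph{Two nonzero frequencies.} For the $W$ component,
\begin{align*}
\norm{\phi^1\partial_XW+\phi^3\partial_ZW}_{1,0}+\norm{W\partial_yW}_{1,0}&\lesssim\norm{\phi^{1,3}}_{1,1}\norm W_{1,1}+\norm W_{1,1}\norm W_{2,0},\\
\norm{(\kappa_yW+\phi^3\partial_Z\kappa)\phi^3}_{1,0}&\lesssim\big(\norm W_{1,1}+\varkappa\norm{\phi^3}_{1,1}\big)\norm{\phi^3}_{1,0}.
\end{align*}
For the other two components,
\begin{align*}
\norm{\phi\cdot\nabla\phi^3}_{0,1}&\lesssim\norm{\phi^{1,3}}_{1,1}\norm{\phi^3}_{0,2}+\norm W_{1,1}\norm{\phi^3}_{1,1},\\
\norm{\partial_X(\phi\cdot\nabla\phi^1)}&\lesssim\big(\norm{\phi^1}_{1,1}+\norm{\phi^3}_{1,2}\big)\norm{\partial_X\phi^1}_{0,1}+\norm W_{1,1}\norm{\phi^1}_{1,1}.
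\end{align*}
In the last line we put $\phi^3$ and $\partial_X\phi^3$ in $L^\infty$. Altogether,
\[
\tn{\phi\cdot\nabla\phi}\lesssim\big(\cE+\varkappa\norm\phi_{H^1}\big)\cD .
\]
By \eqref{kappa} and \eqref{bH1}, $\varkappa\norm\phi_{H^1}\lsz\delta\nu^{1/3}\epsilon$. So \eqref{ED} gives
\[
\big\|\ee\tn{\phi\cdot\nabla\phi}\big\|_{L^2}\lsz\nu^{-1/2}\epsilon^2=\delta\nu^{1/2}\epsilon .
\]

\emph{Interaction with $\bar u$.} The same product laws give
\[
\tn{\bar u\cdot\nabla\phi}\lesssim\norm{\bar u}_{1,1}\cD,\qquad \tn{\phi\cdot\nabla\bar u}\lesssim\norm{\phi'}_{1,1}\big(\norm{\bar u^W}_{H^2}+\norm{\bar u^3}_{1,1}\big).
\]
By \eqref{ubar}, $\tn{\cN_{\bar u}}\lesssim\epsilon\cD$. This leads to the same bound as for $\phi\cdot\nabla\phi$. By \eqref{cheap}, both terms also satisfy \eqref{NL2}.

\emph{Interaction with $r$.} The product laws give $\tn{\cN_r}\lesssim\norm r_{H^2}\cE$. The two bounds in \eqref{br}, together with \eqref{ED}, then give
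\[
\big\|\tn{\cN_r}\big\|_{L^2}\lsz\nu^{-1/2}\epsilon^2,\qquad \big\|\ee\tn{\cN_r}\big\|_{L^2}\lsz\nu^{-2/3}\epsilon^2 .
\]
This proves \eqref{NL1}.

For \eqref{NL2} we need the asymmetry of $m$. Let $h$ stand for any of
\[
\partial_XW,\quad\partial_YW,\quad\partial_ZW,\quad\partial_X\phi^3,\quad\partial_Z\phi^3,\quad\partial_X\phi^1,
\]
so that $\norm{\Theta mh}\lesssim\norm\phi_{[\Theta m]}$. Apply the derivatives that define $\norm{\cN_r}_{[m/\Theta]}$. Each resulting term has the form $r\partial_Xh$ or $gh$, where $g$ is one of $\partial_Yr$, $\partial_yr$, $\partial_Zr$. Lemma \ref{lem:mprod} and \eqref{br} give
\[
\norm{\cN_r}_{[m/\Theta]}\lesssim\nu^{-1/2}\norm r_{H^2}\norm\phi_{[\Theta m]}\lesssim\delta\norm\phi_{[\Theta m]} .\qedhere
\]
\end{proof}

\subsection{Estimate on $Q$}

Write \eqref{Q0} as
\begin{equation}\label{Q1}
(\cT-\cK)Q=F_\delta+\Delta\big((\PP\cN)^W+S[\phi^3]\big),
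\end{equation}
where
\[
F_\delta=\big(q\Delta^{-1}-q_0\Delta_0^{-1}\big)\partial_XQ-2\nabla\kappa\cdot\nabla\partial_zp^L-\Delta\kappa\,\partial_zp^L .
\]
For every admissible $\omega$, Lemma \ref{lem:calc} gives $\norm{\omega|\xi|^2p^L}\lesssim\norm{\omega kW}$. Using also $\Delta^{-1}-\Delta_0^{-1}=\Delta_0^{-1}(\Delta_0-\Delta)\Delta^{-1}$, we obtain
\begin{equation}\label{Fdelta}
\norm{\Gamma^{-1}\omega F_\delta}\lesssim\delta\norm{\Gamma^{-1}\omega k|\xi|^{-2}Q}\lesssim\delta\norm{\Gamma\omega Q}.
\end{equation}
By \eqref{m} and Lemma \ref{lem:calc}(iv),
\[
\norm{\Theta^{-1}\mu\Delta(\PP\cN)^W}\lesssim\norm\cN_{[m/\Theta]}.
\]
The viscous coupling is the term for which $\mu$ is needed. By \eqref{m} and \eqref{kappa},
\[
\norm{\Theta^{-1}\mu\Delta S[\phi^3]}\lesssim\nu^{-1/2}\norm{mS[\phi^3]}\lesssim\delta\nu^{1/2}\norm{m|\xi|\phi^3}\lesssim\delta\norm\phi_{[\Theta m]}.
\]
Proposition \ref{prop:lin} and \eqref{NL2} now give, after absorbing \eqref{Fdelta},
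\begin{equation}\label{Qest}
\norm W_{\sX_{m|\xi|}}\approx\norm Q_{\sX_\mu}\le C\epsilon+C(C_0)\delta\epsilon .
\end{equation}

\subsection{Estimates on $\phi^3$ and $\phi^1$}

By \eqref{phi}, $\cT\phi^3=-\partial_zp^L+(\PP\cN)^3$. Since $|k|\alpha/|\xi|^2\approx\Gamma^2$,
\[
\norm{\Gamma^{-1}\alpha m\,\partial_zp^L}\lesssim\norm{\Gamma^{-1}\alpha m\,k|\xi|^{-1}W}\lesssim\norm{\Gamma m|\xi|W}.
\]
Apply \eqref{TDint} with $\omega=\alpha m$. By \eqref{NL2} and \eqref{Qest}, $\norm{\phi^3}_{\sX_{\alpha m}}$ obeys the bound in \eqref{Qest}. Finally, \eqref{null} gives $\partial_X\phi^1=\kappa_y\phi^3-\partial_yW-\partial_Z\phi^3$. Hence
\begin{equation}\label{Aest}
\cA\le C\epsilon+C(C_0)\delta\epsilon,
\end{equation}
which improves \eqref{bA}.

\subsection{$H^1$ estimate on $\phi$}

Pair \eqref{phi} with $-\Delta\phi$ in the original variables. The pressure drops out, and
\[
\frac d{dt}\norm{\nabla\phi}^2+\nu\norm{\Delta\phi}^2\lesssim\big(\norm{\partial_x\phi}+\norm W_{H^1}\big)\norm{\nabla\phi}+\nu^{-1}\norm\cN^2\lesssim\cE\cD+\nu^{-1}\tn\cN^2 .
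\]
Multiplying by $\ee^2$ produces one more term, bounded by $C\nu^{1/3}\ee^2\cD^2$. By \eqref{ED} and \eqref{NL1},
\[
\norm{\ee\nabla\phi}_{L^\infty L^2}^2+\nu\norm{\ee\nabla^2\phi}_{L^2L^2}^2\le C\epsilon^2+C\nu^{-2/3}\cA^2+C(C_0)\delta^2\nu^{-1/3}\epsilon^2 .
\]
With \eqref{Aest}, this improves \eqref{bH1}.

\subsection{Inviscid damping}

We estimate $Q$ a second time, now without $\mu$ and without $\ee$. This is possible because $\kappa$ is small until the nonzero frequencies have decayed. Indeed, by \eqref{kappa}, \eqref{ED} and \eqref{bH1},
\[
\nu^{-1/2}\norm{S[\phi^3]}_{L^2H^1}\lesssim\delta\nu^{1/2}\norm\phi_{L^2H^1}+\delta\nu^{7/6}\norm{\ee\phi}_{L^2H^2}\lsz\delta\epsilon .
\]
By \eqref{NL1}, also $\nu^{-1/2}\norm{(\PP\cN)^W}_{L^2H^1}\lsz\delta\epsilon$. Apply \eqref{high} to \eqref{Q1} with $\omega=1$ and with $\ee$ replaced by $1$. The term $F_\delta$ is absorbed by \eqref{Fdelta}, and $\norm{\Pi Q}_{L^2L^2}$ is bounded by \eqref{Qest}. We obtain
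\[
\norm W_{L^2H^1}\lesssim\norm{\Gamma Q}_{L^2L^2}\le C\epsilon+C(C_0)\delta\epsilon,
\]
which improves \eqref{bID}.

\section{Zero frequency velocity estimates}

The energy estimates of this section are carried out in the variables $(y,z)$. The second component of a divergence free $L^2$ field on $\R\times\T$ has zero average in $z$. In particular,
\begin{equation}\label{Poinc}
\norm{w^2}_{H^j}\lesssim\norm{\nabla w}_{H^j},\qquad \norm{\rho^2}\lesssim\norm{\nabla\rho}.
\end{equation}

\subsection{The streak}\label{sec:streak}

\begin{proof}[Proof of Proposition \ref{prop:streak}]
(i) The transport terms in \eqref{streak} vanish in the $L^2$ estimates. Also $U'w^2$ has zero average in $z$, so $|\jap{U'w^2,b}|\lesssim\norm{\nabla w}\norm{\nabla b}$. With \eqref{Poinc} and the Sobolev product law,
\begin{align*}
\tfrac12\tfrac d{ds}\norm w_{H^\sigma}^2+\norm{\nabla w}_{H^\sigma}^2&\lesssim\norm w_{H^\sigma}\norm{\nabla w}_{H^\sigma}^2,\\
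\tfrac12\tfrac d{ds}\norm b_{H^\sigma}^2+\norm{\nabla b}_{H^\sigma}^2&\lesssim\norm w_{H^\sigma}\norm{\nabla b}_{H^\sigma}^2+\norm{\nabla w}_{H^\sigma}\norm{\nabla b}_{H^\sigma}.
\end{align*}
For small $\delta$ this bounds $(b,w)$ as claimed. The bounds on $\partial_sb$ follow from the equation. The last bound follows from them and from $\norm{b(0)}_{H^\sigma}\le\delta\nu$.

(ii) Write the solution as $(b,\epsilon w)(\epsilon t)$. Then $(b,w)$ solves \eqref{streak} with viscosity $\nu/\epsilon\le1$, profile $U(\nu s/\epsilon)$ and data $(0,w_*)$. It is bounded in $H^6$ on an interval of $s$ independent of $\nu$ and $\epsilon$. Hence $b(s)=-sU_{in}'w_*^2+O(s^2)$ in $L^2$, uniformly. Take $s$ small and fixed.
\end{proof}

\subsection{$L^2$ estimate on $\rho$}

Pair \eqref{rho} with $\rho$. Of the terms that do not involve $\phi$, only $\nu\int\rho^i\rho^j\partial_iw^j$ survives. Each summand contains either $\rho^2$ or $\partial_zw^3$, and both have zero average in $z$. So this term is bounded by $C\nu\norm{\nabla w}_{L^\infty}\norm\rho\norm{\nabla\rho}$. Its time integral is at most $C\delta\norm\rho_{\sZ^0}^2$.

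Next, $(\phi\cdot\nabla\phi')_0=\dv(\phi'\otimes\phi')_0$ and $\phi'=W(1,0)+\phi^3\mathbf t$, where $\mathbf t=(-\kappa,1)$. We integrate by parts in the terms containing $W$. By Lemma \ref{lem:prod}, they contribute at most $C\cE\norm W_{H^1}\norm{\nabla\rho}$.

Since $\mathbf t\cdot\nabla=\partial_Z$, the remaining term $\dv\big(\mathbf t\otimes\mathbf t\,(\phi^3\phi^3)_0\big)$ involves no $Y$ derivative of $\phi^3$. By \eqref{prod3}, its $L^2$ norm is at most $C\cE^{3/2}\cD^{1/2}$. Therefore \eqref{bID} and \eqref{ED} give
\begin{equation}\label{rhoL2}
\norm\rho_{\sZ^0}\lesssim\nu^{-1/2}\norm\cE_{L^\infty}\norm W_{L^2H^1}+\norm\cE_{L^2}^{3/2}\norm\cD_{L^2}^{1/2}\lsz\nu^{-1/2}\epsilon^2 .
\end{equation}

\subsection{Higher estimates on $\rho$ and $\overline W$}

By Lemma \ref{lem:prod} and \eqref{ubar},
\[
\norm{\nu(w\cdot\nabla\rho+\rho\cdot\nabla w)+\rho\cdot\nabla\rho}_{H^1}\lesssim\epsilon\norm{\nabla\rho}_{H^1}+\nu\norm{\nabla w}_{C^1}\norm\rho_{H^1}.
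\]
With \eqref{brho} and \eqref{NL1}, this gives $\big\|\tn{\cN_0}\big\|_{L^2}\lsz\delta\nu^{1/2}\epsilon$. By \eqref{null},
\[
\norm{(\PP\cN_0)^W}_{H^1}\lesssim\norm{\cN_0^W}_{H^1}+\norm{\cN_0}+\norm{\dv\cN_0}\lesssim\tn{\cN_0}.
\]
By \eqref{kappa}, $\norm{S[\rho^3]}_{L^2H^1}\lesssim\delta\nu^{1/2}\norm\rho_{\sZ^1}$. We apply the energy estimate for the heat equation to the first derivatives of \eqref{rho}, and to the first and second derivatives of \eqref{Wbar}. Using \eqref{rhoL2} for the undifferentiated quantities, we get
\begin{equation}\label{rhoH}
\norm\rho_{\sZ^1}+\norm{\overline W}_{L^\infty H^2}\lsz\delta\epsilon .
\end{equation}
This improves \eqref{brho}.

\subsection{Estimates on $r$}

Consider the $H^2$ energy estimate for \eqref{r}. The transport term vanishes at the $L^2$ level. At the higher levels it is absorbed by the dissipation, because
\[
\norm{\bar u\cdot\nabla r}_{H^1}\lesssim\norm{\bar u}_{1,1}\norm{\nabla r}_{H^1}\lesssim\delta\nu\norm{\nabla r}_{H^1}.
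\]

\emph{The Reynolds stress.} We have
\[
(\phi\cdot\nabla\phi^1)_0=\dv(\phi'\phi^1)_0=(W\partial_y\phi^1+\phi^3\partial_Z\phi^1)_0 .
\]
At the $L^2$ level we use the divergence form and $\norm{\phi'\phi^1}\lesssim\cE\cD$. At the higher levels we use \eqref{prod2} for the term with $W$, and \eqref{prod3} with $f=\phi^3$ or $f=\nabla\phi^3$ for the other one. This gives
\[
\norm{(\phi\cdot\nabla\phi^1)_0}_{H^1}\lesssim\cE\norm\phi_{H^2}+\cE^{1/2}\norm\phi_{H^1}^{1/2}\cD+\cD^{1/2}\norm\phi_{H^2}^{1/2}\cE .
\]
By \eqref{ED} and \eqref{bH1}, each of these quantities is $\lsz\nu^{-5/6}\epsilon^2$ in $L^2_t$. So the Reynolds stress contributes $\lsz\nu^{-4/3}\epsilon^2$ to $\norm r_{\sZ^2}$.

\emph{The lift-up term.} Let $\overline V$ be the average of $V$ in $z$. Then
\[
\rho\cdot\nabla V=\dv\big(\rho(V-\overline V)\big)+\rho^2\partial_y\overline V,
\]
where the last term has zero average in $z$ and $|V-\overline V|\lesssim\norm{\nabla b}_{L^\infty}$. By \eqref{Poinc},
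\[
|\jap{\rho\cdot\nabla V,r}_{H^2}|\lesssim\big(\norm{\nabla\rho}+\norm{\nabla b}_{C^1}\norm\rho\big)\norm{\nabla r}_{H^2}.
\]
The first factor is at most $C\nu^{-1/2}\norm\rho_{\sZ^0}$ in $L^2_t$. With \eqref{rhoL2}, we obtain
\begin{equation}\label{rest}
\norm r_{\sZ^2}\lsz\nu^{-3/2}\epsilon^2=\delta\nu^{-1/2}\epsilon .
\end{equation}

For the short-time bound, we estimate instead $\rho\cdot\nabla V=V_y\overline W$ in $L^1(0,t;H^2)$. By \eqref{rhoH},
\[
\norm{r(t)}_{H^2}\lsz\delta\epsilon t+\nu^{-4/3}\epsilon^2\lesssim\delta\nu^{-1/3}\epsilon\,\ee(t).
\]
These two estimates improve \eqref{br}, and \eqref{quad} follows from \eqref{rhoL2} and \eqref{rest}. The proof of Proposition \ref{prop:boot} is complete. \qed

\appendix

\section{Commutation, product and elliptic estimates}

\subsection{Admissible weights}

\begin{proof}[Proof of Lemma \ref{lem:calc}]
Fix $k$. Integrating the two conditions of admissibility gives
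\begin{equation}\label{temp}
\omega(k,\eta,l)\lesssim\jap{\eta-\eta',l-l'}^{N_1}\omega(k,\eta',l'),
\end{equation}
where $N_1$ depends only on $N_0$. We take $N$ much larger than $N_1$.

(i) Let $\Pi_j$, $j\in\mathbb Z^2$, project on unit cubes in $(\eta,l)$. Only the frequencies of $g$ within $O(1)$ of $j-j'$ contribute to $\Pi_jg\Pi_{j'}$. So this operator has norm $\lesssim\jap{j-j'}^{-N}\norm g_{C^N}$ on $L^2$. We conclude by \eqref{temp} and Schur's test.

(ii) Up to a constant factor, the commutator has the Fourier kernel
\[
\frac{\omega(\eta)-\omega(\eta')}{\eta-\eta'}\,\widehat{\partial_Yg}(\eta-\eta').
\]
The quotient is $\lesssim\jap{\eta-\eta'}^{N_1+1}\omega(\eta')/|\xi'|$, where $\xi'=(k,\eta',l)$. Apply Young's inequality.

(iii) The upper bounds on $\Delta f$, $\Delta_0f$ and $(\Delta-\Delta_0)f$ follow from (i). For small $\delta$ it remains to bound $\omega|\xi|^2f$ by $\omega\Delta_0f$. Fix $(k,l)$. In the variable $U^{-1}(Y)$ the operator $\Delta_0$ is $\partial_y^2-\alpha^2$, so the bound holds for $\omega=1$, uniformly in $\alpha\ge1$. Applying this to $\omega f$ and using (i) and (ii),
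\[
\norm{\omega|\xi|^2f}\lesssim\norm{\omega\Delta_0f}+\norm{\omega|\xi|f}.
\]
The last term is absorbed for $|\xi|\ge R_1$, with $R_1$ large. Its remaining part concerns finitely many $(k,l)$. For these, $\Delta_0^{-1}$ is bounded on $H^{-N_1}(\R)$, and \eqref{temp} gives
\[
\norm{\mathbf 1_{|\xi|\le R_1}\omega|\xi|f}\lesssim\omega(k,0,l)\norm f_{H^{-N_1}}\lesssim\omega(k,0,l)\norm{\Delta_0f}_{H^{-N_1}}\lesssim\norm{\omega\Delta_0f}.
\]

(iv) Write $\PP f=f-\nabla p$ with $\Delta p=\dv f$. By (i), (iii) and \eqref{null},
\[
\norm{\nabla p}_{[\omega]}\lesssim\norm{\omega|\xi|^2p}\lesssim\norm{\omega\dv f}\lesssim\norm f_{[\omega]} .\qedhere
\]
\end{proof}

\subsection{Product estimates}

\begin{lemma}\label{lem:prod}
For functions on $\T\times\R\times\T$,
\begin{gather}
\norm f_{L^\infty}\lesssim\norm f_{1,1},\qquad \norm{fg}\lesssim\norm f_{0,1}\norm g_{1,0},\label{prod1}\\
\norm{fg}_{1,0}\lesssim\norm f_{1,1}\norm g_{1,0},\qquad \norm{fg}_{0,1}\lesssim\norm f_{1,1}\norm g_{0,1},\label{prod2}\\
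\norm{(fg)_0}\lesssim\norm f_{0,2}^{1/2}\norm f_{1,0}^{1/2}\norm g .\label{prod3}
\end{gather}
\end{lemma}

\begin{proof}
The first bound holds because $\sum_{k,l}\int\jap\xi^{-2}\jap\alpha^{-2}d\eta<\infty$. The second follows from the embeddings $H^1\subset L^\infty_YH^{1/2}(\T^2)$ and $H^{1/2}(\T^2)\subset L^4(\T^2)$. Leibniz's rule then gives \eqref{prod2}. For \eqref{prod3}, use $\sup_Y\norm f_{H^1(\T^2)}^2\lesssim\norm f_{0,2}\norm{\partial_Yf}$ and $H^1(\T^2)\subset L^\infty_ZL^2_X$.
\end{proof}

\begin{lemma}\label{lem:mprod}
If $h_0=0$ and $g=g(Y,Z)$, then
\[
\norm{\Theta^{-1}m(gh)}\lesssim\nu^{-1/2}\norm g_{H^1}\norm{\Theta mh},\qquad \norm{\Theta^{-1}m(g\partial_Xh)}\lesssim\nu^{-1/2}\norm g_{H^2}\norm{\Theta mh}.
\]
\end{lemma}

\begin{proof}
Fix $k$. We may assume that $\hat g,\hat h\ge0$. Since $m$ is Lipschitz in $(\eta,l)$, we have on the Fourier side
\begin{equation}\label{split}
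m(gh)\lesssim g\,(mh)+g_1h,\qquad \hat g_1=|(\eta,l)|\,\hat g .
\end{equation}
We use three facts:
\[
\Theta\ge\nu^{1/6},\qquad |\xi|^{1/2}\lesssim\nu^{-1/3}\Theta,\qquad \|\hat h\|_{L^1_{\eta,l}}\lesssim\nu^{-1/3}\norm{\Theta\alpha h}.
\]
The last one follows from the Cauchy--Schwarz inequality and $\int\Theta^{-2}d\eta\lesssim\nu^{-2/3}$. Since $H^{1/2}(\R\times\T)\subset L^4$,
\[
\norm{g\,(mh)}+\norm{g_1h}\lesssim\norm g_{H^1}\big(\norm{|\xi|^{1/2}mh}+\|\hat h\|_{L^1}\big)\lesssim\nu^{-1/3}\norm g_{H^1}\norm{\Theta mh}.
\]
This proves the first bound.

For the second, let $\theta^2=(\nu k^2)^{1/3}+\nu k^2$, so that $\theta\le\Theta$ and $\nu^{1/2}|k|\lesssim\theta^2$. The first term in \eqref{split} contributes at most
\[
\theta^{-1}|k|\,\|\hat g\|_{L^1}\norm{mh}\lesssim\nu^{-1/2}\norm g_{H^2}\norm{\Theta mh}.
\]
The second contributes at most $C\nu^{-1/6}\norm{g_1}_{H^1}\norm{|\xi|^{1/2}kh}$. This obeys the same bound because $|k|\le m$.
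\end{proof}

\subsection{Limiting absorption}

\begin{lemma}\label{lem:LAP}
Assume (M) and (S), and fix $\alpha$ as in (S). Let $\mathcal R=U-U''(\partial_y^2-\alpha^2)^{-1}$. For every non-real $\mathsf c$, the operator $\mathcal R-\mathsf c$ is invertible on $L^2(\R)$. Moreover, uniformly in such $\mathsf c$ and in $s\ge0$,
\[
\norm{(\mathcal R-\mathsf c)^{-1}f}_{H^{-1}}\lesssim\norm f_{H^1}.
\]
\end{lemma}

In the variable $Y=U(y)$, the operator $\mathcal L$ of \S\ref{sec:low} acts on the mode $(k,l)$ as $ik\mathcal R$.

\begin{proof}
The nonlocal part of $\mathcal R$ is compact, so invertibility follows from (S) and the Fredholm alternative. By conjugation we may assume $\im\mathsf c>0$.

The integral $\int h(Y)(Y-\mathsf c)^{-1}dY$ is a constant multiple of $\int_0^\infty\hat h(\eta)e^{i\mathsf c\eta}d\eta$. It is therefore bounded by $C\norm h_{H^{3/4}}$, is continuous in $\mathsf c$ up to the real axis, and tends to zero as $|\mathsf c|\to\infty$. Since $H^{3/4}(\R)$ is an algebra, changing variables gives
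\begin{equation}\label{Hilb}
\norm{g/(U-\mathsf c)}_{H^{-3/4}}\lesssim\norm g_{H^{3/4}}.
\end{equation}

Fix $s$ and suppose that the estimate fails. Then there are $\mathsf c_n$, $f_n\to0$ in $H^1$, and $\psi_n$ with $\norm{\psi_n}_{H^1}=1$, such that
\[
\psi_n''-\alpha^2\psi_n=\frac{g_n}{U-\mathsf c_n},\qquad g_n=U''\psi_n+f_n .
\]
Along a subsequence, $\psi_n\rightharpoonup\psi$ in $H^1$. Since $U''$ and its derivatives decay, $g_n\to U''\psi$ strongly in $H^{3/4}$. By \eqref{Hilb}, $1\lesssim\norm{g_n}_{H^{3/4}}$, so $\psi\neq0$.

If $|\mathsf c_n|\to\infty$, the right side tends weakly to zero and $\psi=0$, a contradiction. So we may assume $\mathsf c_n\to\mathsf c$. If $\mathsf c$ is not real, it is an eigenvalue, contrary to (S). If $\mathsf c=U(y_*)$ is real, then
\[
\psi''-\alpha^2\psi=\frac{U''\psi}{U-\mathsf c-i0}.
\]
Pairing with $\psi$ and taking imaginary parts gives $U''(y_*)|\psi(y_*)|^2=0$. Hence $U''\psi$ vanishes at $y_*$, and by Hardy's inequality the right side belongs to $L^2$. It is then an eigenfunction of $\mathcal R$, again contrary to (S).

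It remains to prove uniformity in $s$ when $\iota=1$. In the variable $Y$, only the nonlocal part of $\mathcal R$ depends on $s$. As an operator from $H^{-1}$ to $H^1$, it is continuous in $s$ and tends to zero as $s\to\infty$. The estimate is stable under perturbations that are small in this norm, and by \eqref{Hilb} it holds when the nonlocal part vanishes. Compactness of $[0,\infty]$ finishes the proof.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BGM} J. Bedrossian, P. Germain and N. Masmoudi. On the stability threshold for the 3D Couette flow in Sobolev regularity. \emph{Ann. of Math.} 185 (2017).

\bibitem{BGMI} J. Bedrossian, P. Germain and N. Masmoudi. Dynamics near the subcritical transition of the 3D Couette flow I: Below threshold case. \emph{Mem. Amer. Math. Soc.} 266 (2020).

\bibitem{BH} R. Beekie and S. He. Transition threshold for strictly monotone shear flows in Sobolev spaces. Preprint.

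\bibitem{CDLZ} Q. Chen, S. Ding, Z. Lin and Z. Zhang. Nonlinear stability for 3D plane Poiseuille flow in a finite channel. Preprint.

\bibitem{CWZ2} Q. Chen, D. Wei and Z. Zhang. Linear inviscid damping and enhanced dissipation for monotone shear flows. \emph{Comm. Math. Phys.} 400 (2023).

\bibitem{CWZ3} Q. Chen, D. Wei and Z. Zhang. Transition threshold for the 3D Couette flow in a finite channel. \emph{Mem. Amer. Math. Soc.} 296 (2024).

\bibitem{CYY} Y. Chen, G. Yang and J. Yu. Nonlinear stability of 3D Couette flow on $\T\times\R^2$ under critical transverse low-frequency control. arXiv:2610.08288.

\bibitem{DZ} S. Dyatlov and M. Zworski. Microlocal analysis of forced waves. \emph{Pure Appl. Anal.} 1 (2019).

\bibitem{EP} T. Ellingsen and E. Palm. Stability of linear flow. \emph{Phys. Fluids} 18 (1975).

\bibitem{FS} F. Faure and J. Sj\"ostrand. Upper bound on the density of Ruelle resonances for Anosov flows. \emph{Comm. Math. Phys.} 308 (2011).

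\bibitem{GNRS} E. Grenier, T. T. Nguyen, F. Rousset and A. Soffer. Linear inviscid damping and enhanced viscous dissipation of shear flows by using the conjugate operator method. arXiv:1804.08291.

\bibitem{Jia} H. Jia. Uniform linear inviscid damping and enhanced dissipation near monotonic shear flows in high Reynolds number regime (I): the whole space case. arXiv:2207.10987.

\bibitem{LZ} H. Li and W. Zhao. Asymptotic stability in the critical space of 2D monotone shear flow in the viscous fluid. arXiv:2306.03555.

\bibitem{LZ2} H. Li and W. Zhao. Viscosity driven instability of shear flows without boundaries. Preprint.

\bibitem{LWZ} T. Li, D. Wei and Z. Zhang. Pseudospectral bound and transition threshold for the 3D Kolmogorov flow. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{LSZ} Z. Li, S. Shen and Z. Zhang. Asymptotic stability threshold of the 2-D monotone shear flow with no-slip boundary condition. arXiv:2603.01797.

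\bibitem{WZ} D. Wei and Z. Zhang. Transition threshold for the 3D Couette flow in Sobolev space. \emph{Comm. Pure Appl. Math.} 74 (2021).

\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao. Linear inviscid damping for a class of monotone shear flow in Sobolev spaces. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{WZZ2} D. Wei, Z. Zhang and W. Zhao. Linear inviscid damping and vorticity depletion for shear flows. \emph{Ann. PDE} 5 (2019).

\end{thebibliography}

\end{document}
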